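\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nR}{\mathbb{R}}
\newcommand{\nA}{\mathbb{A}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\MJ}{\mathrm{MJ}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\res}{res}
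\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Precise inversion of adjunction]{Precise inversion of adjunction for Mather-Jacobian discrepancies and local complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mather-Jacobian minimal log discrepancy of a pair can be computed on any of its log canonical places. The variety is arbitrary, and so is the characteristic. It follows that the precise inversion of adjunction conjectured by Shokurov and Koll\'ar holds for every pair on a normal local complete intersection, with no Cartier, normality or dlt hypothesis. It also follows that geometrically linked varieties, taken with their conductors, have the same minimal log discrepancies. On tame quotients of local complete intersections, where the conjecture is known to fail, we determine exactly when it holds.
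\end{abstract}

\maketitle

\section{Introduction}

\noindent The Mather-Jacobian (MJ for short) theory of de Fernex-Docampo \cite{dFD}, Ishii \cite{Ish} and Ein-Ishii-Musta\c{t}\u{a} \cite{EIM} provides discrepancies and multiplier ideals on every variety. On a normal local complete intersection these are the usual ones. Niu-Ulrich \cite{NU} compared the MJ-multiplier ideal with the canonical sheaf and the conductor, using linkage for the first comparison, and asked how the theory behaves in positive characteristic. In this paper we study how MJ-discrepancies pass to a divisor, to a component and to a link, in all characteristics. We work over an {\em algebraically closed} field $k$. Varieties are reduced, equidimensional, separated and of finite type over $k$.

The problem behind our results is {\em precise inversion of adjunction}, conjectured by Shokurov and Koll\'ar \cite[Chapter 17]{Kol92}. Let $X$ be normal, let $\Delta=S+B$ be an effective $\nR$-divisor with $K_X+\Delta$ $\nR$-Cartier, and let the prime divisor $S$ have coefficient one. The conjecture predicts the equality of minimal log discrepancies
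\begin{equation}\label{eq:PIA}
\mld(W;X,\Delta)=\mld(\rho^{-1}W;S^{\nu},\Diff_{S^\nu}B)
\end{equation}
for every nonempty closed $W\subsetneq S$, where $\rho:S^\nu\to S$ is the normalization. It would allow minimal log discrepancies to be computed by induction on the dimension.

Our first theorem establishes this for MJ-discrepancies, and it allows any divisor over $X$ of log discrepancy zero in place of $S$. Such a divisor $E$ is called a {\em log canonical place}. Adjunction puts a divisor $B_E$ on its normalization $E^\nu$, see Definition \ref{def:adj}. We write $\rho:E^\nu\to X$ for the natural map and $c_X(E)$ for its image.

\begin{theorem}\label{thm:A}
Let $X$ be a variety over $k$ of any characteristic and let $\mf{a}=\prod\mf{a}_i^{t_i}$ be a formal product of ideals with real exponents $t_i\geq0$. Let $E$ be a prime divisor over $X$ with $a_{\MJ}(E;X,\mf{a})=0$. Then for every nonempty closed subset $W\subsetneq c_X(E)$,
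$$\mld_{\MJ}(W;X,\mf{a})=\mld(\rho^{-1}W;E^\nu,B_E).$$
\end{theorem}

\noindent The inversion of adjunction known so far for MJ-discrepancies is due to \cite{dFD} and \cite{Ish}, following Ein-Musta\c{t}\u{a} \cite{EM09}, and to Ishii-Reguera \cite{IR} in positive characteristic. It compares $X$ as a whole with a nonsingular ambient variety. Theorem \ref{thm:A} says that the minimum is already seen on each single log canonical place, exceptional or not. For usual discrepancies it gives the following.

\begin{theorem}\label{thm:B}
Let $X$ be a normal local complete intersection over $k$ of any characteristic and let $\Delta$ be an effective $\nR$-Cartier $\nR$-divisor. For every prime divisor $E$ over $X$ with $a(E;X,\Delta)=0$ and every nonempty closed $W\subsetneq c_X(E)$,
$$\mld(W;X,\Delta)=\mld(\rho^{-1}W;E^\nu,B_E).$$
In particular, \eqref{eq:PIA} holds for all pairs on $X$.
\end{theorem}

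\noindent In characteristic zero, \eqref{eq:PIA} was proved by Ein-Musta\c{t}\u{a}-Yasuda \cite{EMY} for normal divisors on nonsingular varieties, and by Ein-Musta\c{t}\u{a} \cite{EM04} for normal {\em Cartier} divisors on local complete intersections. Kawakita \cite{Kaw} proved the corresponding statement about log canonicity. Very recently, the case of dlt pairs was reduced in \cite{Pre} to lower semicontinuity, which Landi \cite{Lan} has established in characteristic zero. See also \cite{NS4} for fourfolds. In Theorem \ref{thm:B} the divisor need not be $\mathbb{Q}$-Cartier, normal, or even on $X$, and the pair need not be dlt.

Theorem \ref{thm:A} also has a consequence for linkage. We show in Corollary \ref{cor:link} that the MJ-minimal log discrepancy at a point can be computed on any one component through that point. Thus if two normal varieties $X_0$ and $X_1$ are geometrically linked, then the pairs $(X_0,X_0\cap X_1)$ and $(X_1,X_0\cap X_1)$ have equal minimal log discrepancies at each common closed point. The link does not have to be general.

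Some hypothesis on $X$ is needed in Theorem \ref{thm:B}. Nakamura-Shibata proved \eqref{eq:PIA} for klt Cartier divisors on hyperquotient singularities \cite{NS1}, and then found a counterexample without the klt assumption \cite{NS2}. Our last theorem gives both sides of \eqref{eq:PIA} on such spaces.

Let a finite group $G$ of order invertible in $k$ act on an irreducible affine normal local complete intersection $\widetilde X$, freely in codimension one and fixing a closed point $\tilde x$. Let $x$ be its image in $X=\widetilde X/G$, and let $\Delta\geq0$ with $K_X+\Delta$ $\nR$-Cartier. Sorting valuations by their inertia, one writes
$$\mld(x;X,\Delta)=\min_{\sigma\in G}m_\sigma,$$
see \eqref{eq:msigma}. For a divisor $E$ over $X$, choose a divisor $\widetilde E$ over $\widetilde X$ lying above it. We say that $\sigma$ {\em occurs on $\widetilde E$} if it preserves $\widetilde E$ and has a fixed point over $\tilde x$ on some nonsingular $\sigma$-equivariant birational model of $\widetilde E$ that maps to $\widetilde X$.

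\begin{theorem}\label{thm:C}
In this situation, if $a(E;X,\Delta)=0$ and $\{x\}\subsetneq c_X(E)$, then
$$\mld(\rho^{-1}(x);E^\nu,B_E)=\min\{m_\sigma\mid \sigma\text{ occurs on }\widetilde E\}.$$
Hence precise inversion of adjunction holds for $E$ at $x$ if and only if some $\sigma$ minimizing $m_\sigma$ occurs on $\widetilde E$.
\end{theorem}

\noindent All three theorems have one proof. Given a divisor $F$ over $X$, we consider curves in an ambient affine space that follow $F$ at $t=0$ and follow a large multiple of $E$ at $t=\epsilon$. We let $\epsilon$ tend to zero. In the limit the codimensions add and the orders of vanishing at least add. Since $E$ has log discrepancy zero, the limit has log discrepancy at most that of $F$. The limit may have many components. We single out one that stays close to $E$ by making it contain an explicit arc, and this component yields a divisor over $E$.

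The use of jets to compute discrepancies comes from \cite{EMY, ELM, EM09}, and from \cite{Zhu, IR} in positive characteristic. Twisted jets come from \cite{DL, Yas}, and their role in inversion of adjunction, including the question of their existence on the divisor, was brought out in \cite{NS1,NS2,NS3}. Colliding two marked points is the factorization structure of jet spaces \cite{BD}. We prove all the facts about jets that we need, and we use resolution of singularities only in dimension two.

\section{Mather-Jacobian log discrepancies}

\noindent All valuations are trivial on $k$. A {\em divisorial valuation} is one of the form $q\ord_F$, with $F$ a prime divisor on a normal model and $q$ a positive integer.

Let $L$ be a function field of transcendence degree $n\geq1$, let $v:L^*\to\nZ$ be a valuation, and let $\omega$ be a nonzero rational $n$-form. Put
$$A_v(\omega):=\sup_y\ v\Big(\frac{\omega}{\dlog y_1\wedge\cdots\wedge\dlog y_n}\Big),$$
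where $y\in(L^*)^n$ runs over the tuples for which the denominator is nonzero. This is the additive form of Temkin's K\"ahler seminorm \cite{Tem}. The next lemma is familiar in other formulations, and we include its short proof.

\begin{lemma}\label{lem:div}
If $v=q\ord_F$, then $A_v(\omega)=q(\ord_F\omega+1)$. Conversely, if $v$ is nontrivial and $A_v(\omega)<\infty$, then $v$ is divisorial.
\end{lemma}
\begin{proof}
A wedge of logarithmic differentials has at most a simple pole along $F$. The pole is present if $y_1$ is a uniformizer and $y_2,\dots,y_n$ lift a separating transcendence basis of $k(F)$. This gives the formula.

For the converse, let $O$ be the valuation ring of $v$ and $\kappa$ its residue field. For $y_i\in O$ the integers $v(\omega/dy_1\wedge\cdots\wedge dy_n)$ are at most $A_v(\omega)$, so some choice of $y$ maximizes them. By Cramer's rule, these $dy_i$ form a basis of the image of $\Omega_{O/k}$ in $\Omega_{L/k}$. Therefore
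$$n\leq\dim_\kappa(\Omega_{O/k}\otimes\kappa)\leq 1+\dim_\kappa\Omega_{\kappa/k}\leq1+\trdeg_k\kappa .$$
The second inequality is the conormal sequence. The third holds because $k$ is perfect, as one sees by passing to the limit over finitely generated subfields of $\kappa$. A nontrivial valuation whose residue field has transcendence degree at least $n-1$ is divisorial \cite[VI, \S14]{ZS}.
\end{proof}

Let $Y$ be normal and let $B$ be an $\nR$-divisor, not necessarily effective, with $K_Y+B$ $\nR$-Cartier. The log discrepancy of a divisorial valuation $v$ centered on $Y$ is
$$a(v;Y,B)=A_v(\omega)-v(\Div\omega+B).$$
We let $\mld(W;Y,B)$ be the infimum of these numbers over all divisorial $v$ with center in $W$. It is $-\infty$ as soon as one of them is negative, since multiples of $v$ are allowed.

\begin{definition}\label{def:MJ}
Let $X$ be a variety of dimension $d$ and $\mf{a}=\prod\mf{a}_i^{t_i}$ a finite formal product with $t_i\in\nR_{\geq0}$, where no $\mf{a}_i$ vanishes on a component of $X$. For a component $X_0$, take a proper birational morphism $Y\to X_0$ with $Y$ normal, such that $\Jac_X\cdot\sO_Y=\sO_Y(-J_{Y/X})$ and $\mf{a}_i\cdot\sO_Y=\sO_Y(-Z_i)$ are invertible. Then $\wedge^d\Omega_X$ generates an invertible subsheaf $\sO_Y(K_Y-\widehat K_{Y/X})$ of $\omega_Y$, as the proof of Lemma \ref{lem:local} shows. Put
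$$B_Y:=J_{Y/X}-\widehat K_{Y/X}+\sum t_iZ_i .$$
The {\em MJ-log discrepancy} of a divisorial valuation $v$ of $k(X_0)$ centered on $X$ is $a_{\MJ}(v;X,\mf{a}):=a(v;Y,B_Y)$. Its infimum over all components and all $v$ with center in $W$ is $\mld_{\MJ}(W;X,\mf{a})$.
\end{definition}

\begin{definition}\label{def:adj}
Let $E$ be a prime divisor of coefficient one in a pair $(Y,B)$. Choose a rational top form $\omega$ with a simple pole along $E$. The $\nR$-Cartier divisor $\Div\omega+B$ does not contain $E$, and the {\em different} \cite[Section 4.1]{Kol13} is
$$B_E:=(\Div\omega+B)|_{E^\nu}-\Div(\res_E\omega).$$
For a log canonical place $E$ over $X$ we apply this to a proper normal model $Y$ containing $E$. We take $B=B_Y$ in the MJ case, and the crepant pullback of $\Delta$ in the usual case.
\end{definition}

Let $w$ be a nontrivial $\nZ$-valued valuation of $k(E)$ centered on $E$, and put $L=k(Y)$. By an {\em extension} of $w$ we mean a homomorphism $\lambda:L^*\to\nZ$ with $\lambda(f)=w(f|_E)$ whenever $\ord_Ef=0$. Then $\nu=(\ord_E,\lambda)$ is a valuation for the lexicographic order on $\nZ^2$, and its valuation ring does not depend on $\lambda$. Write $\Div\omega+B=\sum \theta_j\Div\varphi_j$ near the center of $\nu$, with $\theta_j\in\nR$ and $\varphi_j\in L^*$. As $\sum \theta_j\ord_E\varphi_j=0$, for divisorial $w$ we get
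\begin{equation}\label{eq:diff}
a(w;E^\nu,B_E)=A_w(\res_E\omega)-\sum \theta_j\lambda(\varphi_j).
\end{equation}
In particular this number does not depend on the model $Y$.

To treat quotients along with everything else, we carry a grading through the argument. Theorems \ref{thm:A} and \ref{thm:B} only need the case $r=1$ below. In that case the words {\em homogeneous}, {\em invariant} and {\em twisted} impose no condition.

\begin{setting}\label{set}
Let $r\geq1$ be invertible in $k$. The ring $R=k[x_1,\dots,x_N]$ is graded by $\nZ/r$ with the $x_i$ homogeneous; equivalently, $\mu_r$ acts diagonally on $\nA^N$. We regard degrees as integers in $[0,r)$. The variety $X\subset\nA^N$ has dimension $d$ and codimension $c\geq1$, and its ideal has nonzero homogeneous generators $f_1,\dots,f_m$. The ideals $\mf{a}_i$ are homogeneous. {\em If $r>1$, we assume that $X$ is irreducible and $m=c$.} Put $b_l=\deg f_l$ and $b=\sum b_l$. In both cases, the degrees of any $c$ of the generators add up to $b$.
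\end{setting}

Let $X_0$ be a component of $X$ with function field $L$. For a subset $g$ of $c$ generators and a subset $J$ of $d$ variables, let $\delta_{g,J}$ be the Jacobian determinant of $g$ with respect to the variables outside $J$. These minors generate $\Jac_X$. Write $dx$, $dx_J$ and $dg$ for the corresponding wedge products. If some $\delta_{g,J}$ is nonzero on $X_0$, the Poincar\'e residue $\omega_g$ is the rational $d$-form on $X_0$ characterized by
\begin{equation}\label{eq:res}
\frac{dg\wedge\eta}{dx}\Big|_{X_0}=\frac{\eta|_{X_0}}{\omega_g}
\end{equation}
for all $d$-forms $\eta$ on $\nA^N$ that are regular at the generic point of $X_0$. Thus $dx_J=\pm\delta_{g,J}\,\omega_g$ for every $J$. This is the comparison with complete intersections used in \cite{EM09} and \cite{NU}.

\begin{lemma}\label{lem:local}
Let $\nu$ be a valuation of $L$, of any rank, centered on $X$. Choose $(g,J)$ with $\nu(\delta_{g,J})$ minimal and $h_i\in\mf{a}_i$ with $\nu(h_i)$ minimal. Then near the center of $\nu$ on $Y$,
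$$B_Y=-\Div\omega_g+\sum t_i\Div h_i .$$
\end{lemma}
\begin{proof}
At the center of $\nu$, the invertible ideals $\Jac_X\cdot\sO_Y$ and $\mf{a}_i\cdot\sO_Y$ are generated by $\delta_{g,J}$ and $h_i$. So all the ratios $dx_{J'}/dx_J=\pm\delta_{g,J'}/\delta_{g,J}$ are regular there, and $dx_J$ generates the image of $\wedge^d\Omega_X$. Hence $\widehat K_{Y/X}-J_{Y/X}=\Div dx_J-\Div\delta_{g,J}=\Div\omega_g$.
\end{proof}

Taking $\nu=(\ord_E,\lambda)$ in the lemma, formula \eqref{eq:diff} becomes
\begin{equation}\label{eq:aw}
a(w;E^\nu,B_E)=A_w(\res_E\omega)+\lambda(\omega_g/\omega)-\sum t_i\lambda(h_i).
\end{equation}
For the same $g$ and $h_i$, the fact that $E$ has coefficient one in $B_Y$ reads
\begin{equation}\label{eq:zero}
\ord_E\omega_g+1-\sum t_i\ord_Eh_i=0 .
\end{equation}

\begin{definition}
A $\nZ$-valued valuation $v$ of a $\nZ/r$-graded field is {\em twisted} if $v(f)\equiv\deg f\pmod r$ for every homogeneous $f\neq0$. A {\em chart} is a nonsingular irreducible affine $\mu_r$-variety $U$ with an equivariant birational morphism $\pi$ to a component of $X$, together with homogeneous functions $s_1,\dots,s_d$ that define an \'etale map $U\to\nA^d$.
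\end{definition}

If $v$ is twisted, then $v(f)$ is the minimum of the values of the homogeneous components of $f$. So $v$ is invariant, and $\mu_r$ acts trivially on its residue field. It follows that a twisted $v=q\ord_F$ centered on $X$ has a chart in which $F=\{s_1=0\}$ is fixed pointwise and $s_2,\dots,s_d$ are invariant. We call this a {\em chart for $v$}. Note that $q\equiv\deg s_1\pmod r$.

\begin{lemma}\label{lem:chart}
Let $E$ be an invariant prime divisor over $X$, and let $w=q\ord_D$ be a twisted divisorial valuation of $k(E)$ centered on $X$. There is a chart in which $E=\{s_1=0\}$ and $D=\{s_1=s_2=0\}$, the subvariety $D$ is fixed pointwise, and $s_3,\dots,s_d$ are invariant.
\end{lemma}
\begin{proof}
The valuation ring $O_\nu$ of $\nu=(\ord_E,\lambda)$ is invariant. Its residue field $k(D)$ has transcendence degree $d-2$ and trivial action. Adjoin to the coordinate ring of $X_0$ invariant elements of $O_\nu$ whose residues generate $k(D)$, and an invariant nonunit of $O_\nu$ of order zero along $E$. Localizing at the center of $\nu$ gives a two-dimensional local domain on which $\ord_E$ is centered at a prime of height one.

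Now alternately normalize and blow up the closed point, always localizing at the center of $\nu$. By Lipman's theorem \cite{Lip}, the local ring becomes regular after finitely many steps. Further blow-ups of the closed point make the curve $E$ regular too. All these steps are equivariant. Since $r$ is invertible, we can choose homogeneous regular parameters $s_1,s_2$ with $s_1$ defining $E$, and invariant lifts $s_3,\dots,s_d$ of a separating transcendence basis of $k(D)$. Spreading out gives the chart.
\end{proof}

\section{Inversion of adjunction along a log canonical place}

\noindent We keep Setting \ref{set} until the proof of Theorem \ref{thm:A}. We first prove four lemmas on jets.

Let $Z$ be a nonsingular affine $\mu_r$-variety with homogeneous \'etale coordinates $z_1,\dots,z_N$ of degrees $e_1,\dots,e_N$. Give $t$ degree one modulo $r$. For a positive multiple $n$ of $r$, let $\sJ_n(Z)$ be the space of degree-preserving homomorphisms $\sO(Z)\to k[t]/(t^n)$. Such a jet consists of a fixed point of $Z$ and truncated series $z_i(t)\in t^{e_i}k[t^r]$ whose values at $t=0$ are the coordinates of that point. So $\sJ_n(Z)$ is \'etale over an affine space of dimension $Nn/r$.

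For an irreducible closed $V\subset\sJ_n(Z)$, let $\ord_Vf\in[0,n]$ be the order of a function $f$ along the generic jet of $V$, and put
$$\wt V:=r\codim V+\sum e_i .$$
For example, if $0\leq q_i<n$ and $q_i\equiv e_i\pmod r$, then each component of $\{\ord z_i\geq q_i\text{ for all }i\}$ has weight $\sum q_i$. Weights do not change under taking inverse images in higher jet spaces.

\begin{lemma}\label{lem:cov}
Let $\Psi:Z\to\nA^N$ be given by homogeneous functions $\Psi_j$ of degrees $e'_j$, and grade the target accordingly. Let $\delta=\det(\partial\Psi_j/\partial z_i)$. If $\ord_V\delta<n$, then
$$\wt\overline{\Psi(V)}\leq\wt V+\ord_V\delta .$$
\end{lemma}
\begin{proof}
Take a general jet of $V$ and lift it to a degree-preserving arc $\gamma$. The tangent spaces of the two jet spaces are free $k[t^r]/(t^n)$-modules of rank $N$. The differential between them is the reduction of the matrix $\big(t^{e_i-e'_j}\,\partial\Psi_j/\partial z_i(\gamma)\big)$, whose entries lie in $k[[t^r]]$. Its determinant has $t$-order $e=\ord_V\delta+\sum e_i-\sum e'_j$. By the Smith normal form, the kernel of the differential has dimension at most $e/r$. Hence so does the fiber of $\Psi$ at our jet, and $\dim\overline{\Psi(V)}\geq\dim V-e/r$.
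\end{proof}

\begin{lemma}\label{lem:val}
Let $V\subset\sJ_n(\nA^N)$ be irreducible and closed. Let $v$ be the order along the generic degree-preserving arc whose truncation lies in $V$. Then $v$ is a twisted valuation of $k(\nA^N)$, and $A_v(dx)\leq\wt V$.
\end{lemma}
\begin{proof}
A nonzero polynomial cannot vanish on all lifts of a given jet. So $v$ is a valuation, and it is clearly twisted.

Let $y_1,\dots,y_N$ be homogeneous polynomials with Jacobian determinant $\delta\neq0$. Replace $V$ by its inverse image at a sufficiently high level. The map $(y_1,\dots,y_N)$ sends $V$ into a set of weight $\sum v(y_j)$. Lemma \ref{lem:cov} gives $\sum v(y_j)\leq\wt V+v(\delta)$, that is,
$$v(\dlog y_1\wedge\cdots\wedge\dlog y_N/dx)\geq-\wt V .$$
If a polynomial $y$ has nonzero homogeneous components $y_{(i)}$, then $\dlog y=\sum(y_{(i)}/y)\dlog y_{(i)}$ with $v(y_{(i)}/y)\geq0$. So the inequality extends by multilinearity to all polynomials, and then to all rational functions.
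\end{proof}

The next lemma thickens the arcs of a divisor over $X$ to a family of jets of $\nA^N$. It is a parametrized version of the dimension count in \cite[Section 8]{EM09}. We write $\alpha(F)=a_{\MJ}(F;X,\sO_X)$. For $f\in R$, we put $\ord_Ff=\infty$ if $f$ vanishes on the component of $X$ over which $F$ lies.

\begin{lemma}\label{lem:tube}
Let $q\ord_F$ be a twisted divisorial valuation over $X$ with a chart $\pi:U\to X$, and put $j=\ord_F\Jac_X$. Let $M\geq2qj+r$ be a multiple of $r$. For $n\gg0$ there is an irreducible closed $V\subset\sJ_n(\nA^N)$ such that
\begin{itemize}
\item[(1)] $V$ contains $\pi\circ\gamma$ for each field-valued point $\gamma$ of $\sJ_n(U)$ with $\ord_\gamma s_1\geq q$;
\item[(2)] $\ord_Vf\geq\min(q\ord_Ff,\,M/2)$ for all $f\in R$;
\item[(3)] $\ord_Vf_l\geq M+b_l$ for $1\leq l\leq m$;
\item[(4)] $\wt V\leq q\,\alpha(F)+cM+b$.
\end{itemize}
\end{lemma}
\begin{proof}
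After renumbering, $\delta=\delta_{g,J}$ has order $j$ along $F$ for $g=(f_1,\dots,f_c)$ and $J=\{x_1,\dots,x_d\}$. By Lemma \ref{lem:local}, $\alpha(F)=\ord_F\omega_g+1$. Let $T=(\partial f_l/\partial x_{d+i})_{l,i\leq c}$, pulled back to $U$, and let $T^{\mathrm{adj}}$ be its adjugate. Define
$$\Psi:U\times\nA^c\longrightarrow\nA^N,\qquad\Psi(y,z)=\pi(y)+\big(0,\,T^{\mathrm{adj}}(y)\,z\big).$$
We have $\deg\delta\equiv qj\pmod r$, so $\Psi$ is equivariant if $z_l$ is given degree $b_l-qj$ modulo $r$. Let $V'\subset\sJ_n(U\times\nA^c)$ be defined by
$$\ord s_1\geq q,\qquad\ord z_l\geq M+b_l-qj\quad(1\leq l\leq c).$$
This is the product of $F$ with an affine space, and its weight is $q+cM+b-cqj$. Put $V=\overline{\Psi(V')}$.

Setting $z=0$ gives (1). We have $f\circ\Psi\equiv f\circ\pi$ modulo $(z)$, and $M-qj\geq M/2$, which gives (2).

For (3), expand $f_l\circ\Psi$ in powers of $z$. The constant term is zero. The terms in $(z)^2$ have order at least $2(M-qj)\geq M+r$ on $V'$. For $l\leq c$ the linear term is $\delta z_l$, of order at least $M+b_l$. If $l>c$, then $r=1$. By Cramer's rule the coefficients of the linear term are Jacobian minors, so they are divisible by $s_1^j$, and the linear term has order at least $M$.

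Finally, $\Psi^*dx=\delta^{c-1}dx_J\wedge dz=\pm\delta^c\,\omega_g\wedge dz$. So the Jacobian determinant of $\Psi$ has order $q(cj+\ord_F\omega_g)$ on $V'$, and (4) follows from Lemma \ref{lem:cov}.
\end{proof}

We now let two points of the source collide. The set $V_1$ below consists of ordinary jets, on which no grading is imposed.

\begin{lemma}\label{lem:coll}
Let $V_0\subset\sJ_{n_0}(\nA^N)$ and $V_1\subset(k[t]/(t^{n_1}))^N$ be irreducible and closed, and put $n=n_0+rn_1$. Let $\Gamma(\epsilon,t)$ be an $N$-tuple with $\Gamma_i\in t^{\deg x_i}k[[\epsilon,t^r]]$. Assume that $\Gamma(\epsilon,t)\bmod t^{n_0}$ and $\Gamma(\epsilon,\epsilon+t)\bmod t^{n_1}$ are $k((\epsilon))$-points of $V_0$ and $V_1$, respectively. Then there is an irreducible closed $V\subset\sJ_n(\nA^N)$ such that
\begin{itemize}
\item[(1)] $V$ contains $\Gamma(0,t)\bmod t^n$;
\item[(2)] $\wt V=\wt V_0+r\codim V_1$;
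\item[(3)] $\ord_Vf\geq\ord_{V_0}f+r\ord_{V_1}f$ for every homogeneous $f\in R$.
\end{itemize}
\end{lemma}
\begin{proof}
Identify $\sJ_n(\nA^N)$ with the space of tuples of polynomials $\gamma_i\in t^{\deg x_i}k[t^r]$ of degree less than $n$. Put $Q=t^{n_0}(t^r-\epsilon^r)^{n_1}$. Over $\epsilon\neq0$, the map
$$\gamma\longmapsto\big(\gamma(t)\bmod t^{n_0},\ \gamma(\epsilon+t)\bmod t^{n_1}\big)$$
is an isomorphism of vector bundles. This follows from the Chinese remainder theorem for $k[t^r]/(Q)$, since $t\mapsto t^r$ is \'etale at $\epsilon$. Let $\mathcal V\subset\sJ_n(\nA^N)\times\nA^1$ be the closure of the inverse image of $V_0\times V_1$. It is irreducible of dimension $\dim V_0+\dim V_1+1$, and it dominates the $\epsilon$-line.

Weierstrass division of $\Gamma$ by $Q$ leaves a remainder which is a $k[[\epsilon]]$-point of $\sJ_n(\nA^N)\times\nA^1$. By hypothesis its generic point lies in $\mathcal V$. Hence its special point $\Gamma(0,t)\bmod t^n$ lies in the fiber $\mathcal V_0$. Let $V$ be a component of $\mathcal V_0$ through this point. By the principal ideal theorem $\dim V=\dim V_0+\dim V_1$, which gives (2).

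For (3), put $o_i=\ord_{V_i}f$. At a point $(\gamma,\epsilon)$ of $\mathcal V$ with $\epsilon\neq0$, the polynomial $f(\gamma(t))$ is divisible by $t^{o_0}$ and by $(t-\epsilon)^{o_1}$. It lies in $t^{\deg f}k[t^r]$, so it is divisible by $t^{o_0}(t^r-\epsilon^r)^{o_1}$. Divisibility by a monic polynomial is a closed condition, so it persists at $\epsilon=0$.
\end{proof}

The following is the main step of the paper.

\begin{proposition}\label{prop:hard}
Let $E$ be an invariant prime divisor over $X$ with $a_{\MJ}(E;X,\mf{a})=0$, and let $W\subset X$ be a closed subset not containing $c_X(E)$. Let $v$ be a twisted divisorial valuation over $X$ with center in $W$. Assume that each closed point of the center of $v$ is the center on $X$ of some twisted divisorial valuation of $k(E)$. Then there is a twisted divisorial valuation $w$ of $k(E)$, with center in $W$, such that
$$a(w;E^\nu,B_E)\leq a_{\MJ}(v;X,\mf{a}).$$
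\end{proposition}
\begin{proof}
Write $v=q\ord_F$. Let $X_0$ be the component over which $E$ lies, $P\subset R$ its ideal, and $L$ its function field. The divisor $F$ may lie over a different component.

\smallskip
{\em Step 1: two families of jets.} Apply Lemma \ref{lem:tube} to $v$, with a number $M_0$ so large that $M_0/2\geq\max(1,v(\mf{a}_i))$ for all $i$. We obtain $V_0\subset\sJ_{n_0}(\nA^N)$, which stays fixed from now on. Let $x$ be the image of a closed point of $F$ in its chart. By Lemma \ref{lem:tube}(1), the constant jet at $x$ lies in $V_0$.

By the hypothesis and Lemma \ref{lem:chart}, there is a chart $U$ with $E=\{s_1=0\}$ and a fixed closed point $y\in E$ over $x$. We may assume that all the $s_i$ vanish at $y$. For an integer $K>\ord_E\Jac_X$, apply Lemma \ref{lem:tube} to $K\ord_E$ and this chart, forgetting the grading, with $M=2K^2$. We obtain an irreducible set $V_{1,K}$ of ordinary jets with
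$$\codim V_{1,K}\leq K\alpha(E)+2cK^2 .$$

\smallskip
{\em Step 2: a family of arcs lying in both.} Since $k((t))$ has infinite transcendence degree over $k$, we can choose series $\phi_i\in t^{n_0+\deg s_i}k[[t^r]]$, for $2\leq i\leq d$, that are algebraically independent over $k$. Through $\widehat{\sO}_{U,y}=k[[s_1,\dots,s_d]]$, define
$$\Phi:\sO(U)\longrightarrow k[[t,u]],\qquad s_1\mapsto t^{n_0+\deg s_1}u,\qquad s_i\mapsto\phi_i(t)\quad(i\geq2).$$
It preserves degrees if $u$ has degree zero. Modulo $u$, it induces a map $\sO(E)\to k[[t]]$ whose image has transcendence degree $d-1$. That map is therefore injective. So for each $f\in R\setminus P$ we can write
\begin{equation}\label{eq:wedge}
\Phi(f)\equiv u^{\ord_Ef}\,\psi_f(t)\pmod{u^{\ord_Ef+1}},\qquad\psi_f\neq0 .
\end{equation}

Let $\Gamma_K(\epsilon,t)$ be obtained from $(\Phi(x_1),\dots,\Phi(x_N))$ by the substitution $u=(t^r-\epsilon^r)^K$. Modulo $t^{n_0}$ it is the constant jet at $x$, which lies in $V_0$. Its expansion at $t=\epsilon$ comes from a jet of $U$ with $\ord s_1\geq K$, so it lies in $V_{1,K}$. Thus Lemma \ref{lem:coll} applies. Let $v_K$ be the valuation of $k(\nA^N)$ that Lemma \ref{lem:val} attaches to the resulting set.

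\smallskip
{\em Step 3: estimates.} Put $M_K=M_0+2rK^2$. Lemmas \ref{lem:val}, \ref{lem:tube} and \ref{lem:coll} give
\begin{align}
A_{v_K}(dx)&\leq q\,\alpha(F)+rK\alpha(E)+cM_K+b,\label{eq:1}\\
v_K(f_l)&\geq M_K+b_l,\label{eq:2}\\
v_K(f)&\geq\min(v(f),M_0/2)+rK\min(\ord_Ef,K)\qquad(f\in R).\label{eq:3}
\end{align}
The last inequality is first obtained for homogeneous $f$. It extends to all $f$ because $v$ and $\ord_E$ are invariant, so their values do not drop on passing to a homogeneous component.

The arc $\Gamma_K(0,t)$ is a specialization of the generic arc defining $v_K$. So \eqref{eq:wedge} and \eqref{eq:3} show that for each $f\in R\setminus P$ and all $K\gg0$,
\begin{equation}\label{eq:4}
rK\ord_Ef\ \leq\ v_K(f)\ \leq\ rK\ord_Ef+\ord_t\psi_f .
\end{equation}
For $f\in P$, \eqref{eq:3} gives $v_K(f)\geq rK^2$.

Now let $g=(g_1,\dots,g_c)$ be any $c$ of the generators, and let $h_i\in R$ lift any elements of the $\mf{a}_i$. We combine \eqref{eq:1}--\eqref{eq:3} with $t_i\geq0$ and $\alpha(E)=\sum t_i\ord_E\mf{a}_i$. All terms involving $K$ cancel, and for $K\gg0$ we obtain
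\begin{equation}\label{eq:5}
A_{v_K}(dx)-\sum_{l=1}^cv_K(g_l)-\sum t_iv_K(h_i)\ \leq\ a_{\MJ}(v;X,\mf{a}).
\end{equation}

\smallskip
{\em Step 4: the limit valuation.} Fix a nonprincipal ultrafilter on the set of indices $K$, and say ``almost all $K$'' for a set of indices belonging to it. For $\varphi\in L^*$ choose a lift $\tilde\varphi\in R_P^*$. By \eqref{eq:4}, the integers $v_K(\tilde\varphi)-rK\ord_E\varphi$ are bounded. So there is a unique integer $\lambda(\varphi)$ with
\begin{equation}\label{eq:6}
v_K(\tilde\varphi)=rK\ord_E\varphi+\lambda(\varphi)\quad\text{for almost all }K.
\end{equation}
It does not depend on the lift, because $v_K/K$ tends to infinity on every element of $PR_P$.

For large $K$, finitely many numbers of the form \eqref{eq:6} are ordered as the pairs $(\ord_E\varphi,\lambda(\varphi))$ are ordered lexicographically. Hence $\nu=(\ord_E,\lambda)$ is a valuation of $L$, and it is nonnegative on $R/P$. It follows that $\lambda$ is an extension of a $\nZ$-valued valuation $w$ of $k(E)$ centered on $X$. Homogeneous elements of $k(E)$ have homogeneous lifts to $R_P$, and each $v_K$ is twisted, so $w$ is twisted.

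If $f\in R$ vanishes on $W$ but not on $c_X(E)$, then $w(f|_E)\geq1$ by \eqref{eq:3}. Such an $f$ exists. So $w$ is nontrivial and its center lies in $W$.

\smallskip
{\em Step 5: its log discrepancy.} Choose $g$ and $h_i$ for $\nu$ as in Lemma \ref{lem:local}, and fix a rational $d$-form $\omega$ with a simple pole along $E$. Let $\bar y_2,\dots,\bar y_d\in k(E)^*$ be any elements with $\eta=\dlog\bar y_2\wedge\cdots\wedge\dlog\bar y_d\neq0$. Lift them to $y_2,\dots,y_d\in L$, and put $y_1=s_1$. Then $\omega_y=\dlog y_1\wedge\cdots\wedge\dlog y_d$ has a simple pole along $E$ with residue $\eta$. By \eqref{eq:res}, the function
$$\vartheta=\frac{dx}{dg\wedge\dlog\tilde y_1\wedge\cdots\wedge\dlog\tilde y_d}$$
is a unit of $R_P$ lifting $\omega_g/\omega_y$. Testing the definition of $A_{v_K}(dx)$ on the tuple $(g,\tilde y)$ gives
$$A_{v_K}(dx)\geq v_K(\vartheta)+\sum v_K(g_l).$$
Together with \eqref{eq:5}, this yields $v_K(\vartheta)-\sum t_iv_K(h_i)\leq a_{\MJ}(v;X,\mf{a})$.

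Expand the left side by \eqref{eq:6}. The coefficient of $rK$ vanishes by \eqref{eq:zero}. Since $\lambda(\omega/\omega_y)=w(\res_E\omega/\eta)$, what remains is
$$w\Big(\frac{\res_E\omega}{\eta}\Big)+\lambda(\omega_g/\omega)-\sum t_i\lambda(h_i)\ \leq\ a_{\MJ}(v;X,\mf{a}).$$
Take the supremum over $\eta$. We see that $A_w(\res_E\omega)$ is finite, so $w$ is divisorial by Lemma \ref{lem:div}. The desired inequality now follows from \eqref{eq:aw}.
\end{proof}

The opposite inequality is the easy direction of adjunction.

\begin{proposition}\label{prop:easy}
Let $E$ be as in Proposition \ref{prop:hard}, and let $w$ be a twisted divisorial valuation of $k(E)$ centered on $X$. There is a twisted divisorial valuation $v$ over $X$, with the same center on $X$, such that $a_{\MJ}(v;X,\mf{a})=a(w;E^\nu,B_E)$.
\end{proposition}
\begin{proof}
Write $w=q\ord_D$ and take the chart of Lemma \ref{lem:chart}. For a positive integer $K\equiv\deg s_1\pmod r$, let $v_K$ be the monomial valuation at the generic point of $D$ with $v_K(s_1)=K$ and $v_K(s_2)=q$. It is divisorial and has the same center on $X$ as $w$. It is twisted, because $q\equiv\deg s_2$ and the action on $k(D)$ is trivial.

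Let $\lambda$ be the extension of $w$ with $\lambda(s_1)=0$. For each rational function $\varphi\neq0$ we have $v_K(\varphi)=K\ord_E\varphi+\lambda(\varphi)$ when $K\gg0$. So the $g$ and $h_i$ chosen for $(\ord_E,\lambda)$ in Lemma \ref{lem:local} also serve for $v_K$ with $K\gg0$. The form $\omega=\dlog s_1\wedge\dlog s_2\wedge ds_3\wedge\cdots\wedge ds_d$ satisfies $A_{v_K}(\omega)=0=A_w(\res_E\omega)$. By \eqref{eq:zero} and \eqref{eq:aw},
$$a_{\MJ}(v_K;X,\mf{a})=v_K(\omega_g/\omega)-\sum t_iv_K(h_i)=a(w;E^\nu,B_E).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Each side is the infimum of its values on the members of an affine cover that meet $W$. So we may assume that we are in Setting \ref{set} with $r=1$. The map $\rho:E^\nu\to c_X(E)$ is proper and surjective. Thus the right side is the infimum of $a(w;E^\nu,B_E)$ over the divisorial valuations of $k(E)$ whose center on $X$ lies in $W$.

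We have $\dim E\geq1$, since $\emptyset\neq W\subsetneq c_X(E)$. Every closed point $x\in W$ is then the center of a divisorial valuation of $k(E)$: take one centered at a closed point of $\rho^{-1}(x)$. So the hypothesis of Proposition \ref{prop:hard} is always satisfied, and Propositions \ref{prop:hard} and \ref{prop:easy} give the two inequalities.
\end{proof}

\section{Local complete intersections, links and quotients}

\noindent We now translate the results of Section 3 into statements on usual discrepancies.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The question is local. An effective $\nR$-Cartier divisor is a positive combination of effective Cartier divisors, so we can write $\Delta=\sum t_i\Div h_i$ with $h_i$ regular and $t_i>0$. We may also assume that $X$ is cut out in $\nA^N$ by $c$ equations $g$. Then $\omega_g$ generates $\omega_X$. For $\mf{a}=\prod(h_i)^{t_i}$, Lemma \ref{lem:local} shows that $K_Y+B_Y$ is the pullback of $K_X+\Delta$. So the first assertion is Theorem \ref{thm:A}.

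If $E=S$ lies on $X$, then by \eqref{eq:diff} the pairs $(E^\nu,B_E)$ and $(S^\nu,\Diff_{S^\nu}B)$ have the same log discrepancies. This gives \eqref{eq:PIA}.
\end{proof}

\begin{example}
The place $E$ cannot be replaced by its center. Assume $\operatorname{char}k\neq2$. Let $\Delta=\{x^2=zy^2\}\subset\nA^3$, and let $E$ be the exceptional divisor of the blow-up of the $z$-axis. Then $E=\nP^1\times\nA^1$ and $B_E=\{(x/y)^2=z\}$. Both sides in Theorem \ref{thm:B} equal $1$ at the origin. The boundary that subadjunction puts on the $z$-axis has coefficient $1/2$ at the origin, which gives the value $1/2$.
\end{example}

\begin{corollary}\label{cor:link}
Let $X$ be a variety of positive dimension, $x\in X$ a closed point, and $X_0$ any component through $x$.
\begin{itemize}
\item[(1)] The number $\mld_{\MJ}(x;X,\mf{a})$ is the infimum of $a_{\MJ}(v;X,\mf{a})$ over the divisorial valuations $v$ of $k(X_0)$ with center $x$.
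\item[(2)] If $X$ is a local complete intersection and $C$ is the conductor divisor on the normalization $\rho:X_0^\nu\to X_0$, then $\mld(\rho^{-1}(x);X_0^\nu,C)$ does not depend on $X_0$.
\end{itemize}
In particular, if $X_0$ and $X_1$ are distinct irreducible normal varieties whose union is a local complete intersection, then for every closed point $x\in X_0\cap X_1$,
$$\mld(x;X_0,X_0\cap X_1)=\mld(x;X_1,X_0\cap X_1).$$
\end{corollary}
\begin{proof}
Let $s$ be the coordinate of $\nA^1$. Apply Theorem \ref{thm:A} to $(X\times\nA^1,\mf{a}\cdot(s))$, the place $E=X_0\times\{0\}$, and the point $(x,0)$. If $Y\to X_0$ is as in Definition \ref{def:MJ}, we can use the model $Y\times\nA^1$, and then $(E^\nu,B_E)=(Y,B_Y)$. So the infimum in (1) equals $\mld_{\MJ}((x,0);X\times\nA^1,\mf{a}\cdot(s))$. This number does not depend on $X_0$, which proves (1).

In (2), both $K_Y+B_Y$ and $K_{X_0^\nu}+C$ are pullbacks of $\omega_X$, so (2) is a case of (1). Finally, the conductor of a union of two normal varieties is the ideal of their scheme-theoretic intersection.
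\end{proof}

We turn to quotients, in the situation of Theorem \ref{thm:C}. Put $r=|G|$ and fix a primitive $r$-th root of unity $\zeta$. An element $\sigma\in G$ grades any field on which it acts, the part of degree $i$ being the $\zeta^i$-eigenspace. So we can speak of {\em $\sigma$-twisted} valuations. We recall a standard fact on tame ramification.

\begin{lemma}\label{lem:tame}
Let a subgroup $H\subset G$ act on a function field $L$, not necessarily faithfully. As $\sigma$ runs over $H$, the restrictions to $L^H$ of the $\sigma$-twisted divisorial valuations of $L$ are exactly the valuations $rv_0$ with $v_0$ divisorial. If $v$ restricts to $rv_0$, then $A_v(\omega)=rA_{v_0}(\omega)$ for each nonzero top form $\omega$ of $L^H$.
\end{lemma}
\begin{proof}
A twisted valuation takes values in $r\nZ$ on $L^H$. Conversely, let $v_0=q\ord_D$, and let $\widetilde D$ lie over $D$ with ramification index $e$. Then $e$ divides $r$, and $v=(rq/e)\ord_{\widetilde D}$ restricts to $rv_0$. The inertia group of $\widetilde D$ in $\operatorname{Gal}(L/L^H)$ is identified with $\mu_e$ by its action on the conormal space. Choose $\sigma\in H$ mapping to the element that acts by $\zeta^{rq/e}$. Then $v$ is $\sigma$-twisted. The last assertion is the tame Hurwitz formula.
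\end{proof}

Let $\widetilde\Delta$ be the pullback of $\Delta$, so that $K_{\widetilde X}+\widetilde\Delta$ is the pullback of $K_X+\Delta$. Define
\begin{equation}\label{eq:msigma}
m_\sigma:=\frac1r\inf\{a(v;\widetilde X,\widetilde\Delta)\mid v\text{ is divisorial and $\sigma$-twisted, with center }\tilde x\}.
\end{equation}
The only point over $x$ is $\tilde x$. So Lemma \ref{lem:tame} gives $\mld(x;X,\Delta)=\min_{\sigma\in G}m_\sigma$, as stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $H$ be the stabilizer of $\widetilde E$. Since the ramification is tame, $k(E)=k(\widetilde E)^H$ and $a(\widetilde E;\widetilde X,\widetilde\Delta)=0$. A form with a simple pole along $E$ pulls back to one with a simple pole along $\widetilde E$. Its residue pulls back up to the ramification index, which is invertible in $k$. By \eqref{eq:diff} and Lemma \ref{lem:tame}, we therefore have
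$$\mld(\rho^{-1}(x);E^\nu,B_E)=\frac1r\min_{\sigma\in H}\ \inf_w\ a(w;\widetilde E^\nu,B_{\widetilde E}),$$
where $w$ runs over the $\sigma$-twisted divisorial valuations of $k(\widetilde E)$ with center $\tilde x$.

Such a $w$ exists if and only if $\sigma$ occurs on $\widetilde E$. Indeed, the divisor of $w$ is fixed pointwise on a nonsingular equivariant model containing it. Conversely, at a nonsingular fixed closed point choose homogeneous parameters. The monomial valuation with positive weights congruent to their degrees is $\sigma$-twisted.

Fix a $\sigma$ that occurs, and grade by it. We shrink $\widetilde X$ around $\tilde x$ so as to be in Setting \ref{set}. Embed $\widetilde X$ in an affine space by homogeneous coordinates. Choose homogeneous elements that minimally generate its ideal at $\tilde x$. They generate it after inverting an invariant function $h$ with $h(\tilde x)\neq0$. After adding a coordinate for $1/h$, the open set $\{h\neq0\}$ becomes a complete intersection of homogeneous equations. We may assume that on this set $\widetilde\Delta=\sum t_i\Div h_i$ with $t_i>0$ and $h_i$ regular. Replacing each $h_i$ by $\prod_{j=0}^{r-1}\sigma^jh_i$ and $t_i$ by $t_i/r$, we make the $h_i$ invariant.

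As in the proof of Theorem \ref{thm:B}, the MJ-log discrepancies of $\prod(h_i)^{t_i}$ are the log discrepancies of $(\widetilde X,\widetilde\Delta)$. Propositions \ref{prop:hard} and \ref{prop:easy} with $W=\{\tilde x\}$ now give $\inf_wa(w;\widetilde E^\nu,B_{\widetilde E})=r\,m_\sigma$. The theorem follows.
\end{proof}

\begin{example}
We illustrate Theorem \ref{thm:C} with an example of the kind found in \cite{NS2}. Assume $\operatorname{char}k\neq3$. Let $\sigma$ act on $\nA^5$ with order three and weights $(0,1,2,1,1)$. Let $S\subset X=\nA^5/\langle\sigma\rangle$ be the image of $\widetilde S=\{x_1^3+x_2^3+x_3^3=0\}$, and take $\Delta=S$.

For the identity we have $m_1=\mld(0;\nA^5,\widetilde S)=2$. The monomial valuation with weights $(3,1,2,1,1)$ is $\sigma$-twisted, so $m_\sigma\leq(8-3)/3=5/3$. The variety $\widetilde S$ has an equivariant dominant rational map to the Fermat cubic curve. A valuation of $k(\widetilde S)$ twisted by $\sigma$ or $\sigma^2$ would have a pointwise fixed center on this curve. But the group acts freely on the curve, so only the identity occurs on $\widetilde S$. Hence the right side of \eqref{eq:PIA} at the origin is $2$, while the left side is at most $5/3$.
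\end{example}

\begin{thebibliography}{EMY03}

\bibitem[BD04]{BD} A. Beilinson and V. Drinfeld, {\em Chiral algebras}, Amer. Math. Soc. Colloq. Publ. 51, 2004.

\bibitem[dFD14]{dFD} T. de Fernex and R. Docampo, {\em Jacobian discrepancies and rational singularities}, J. Eur. Math. Soc. 16 (2014), 165--199.

\bibitem[DL02]{DL} J. Denef and F. Loeser, {\em Motivic integration, quotient singularities and the McKay correspondence}, Compositio Math. 131 (2002), 267--290.

\bibitem[EIM16]{EIM} L. Ein, S. Ishii and M. Musta\c{t}\u{a}, {\em Multiplier ideals via Mather discrepancy}, Adv. Stud. Pure Math. 70 (2016), 9--28.

\bibitem[ELM04]{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, {\em Contact loci in arc spaces}, Compos. Math. 140 (2004), 1229--1244.

\bibitem[EM04]{EM04} L. Ein and M. Musta\c{t}\u{a}, {\em Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. 126 (2004), 1355--1365.

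\bibitem[EM09]{EM09} L. Ein and M. Musta\c{t}\u{a}, {\em Jet schemes and singularities}, Proc. Sympos. Pure Math. 80, Part 2 (2009), 505--546.

\bibitem[EMY03]{EMY} L. Ein, M. Musta\c{t}\u{a} and T. Yasuda, {\em Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003), 519--535.

\bibitem[Ish13]{Ish} S. Ishii, {\em Mather discrepancy and the arc spaces}, Ann. Inst. Fourier 63 (2013), 89--111.

\bibitem[IR15]{IR} S. Ishii and A. Reguera, {\em Singularities in arbitrary characteristic via jet schemes}, arXiv:1510.05210.

\bibitem[Kaw07]{Kaw} M. Kawakita, {\em Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007), 129--133.

\bibitem[Kol92]{Kol92} J. Koll\'ar et al., {\em Flips and abundance for algebraic threefolds}, Ast\'erisque 211, 1992.

\bibitem[Kol13]{Kol13} J. Koll\'ar, {\em Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

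\bibitem[Lan26]{Lan} A. Landi, {\em Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[Lip78]{Lip} J. Lipman, {\em Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978), 151--207.

\bibitem[NS22]{NS1} Y. Nakamura and K. Shibata, {\em Inversion of adjunction for quotient singularities}, Algebr. Geom. 9 (2022), 214--251.

\bibitem[NS26a]{NS2} Y. Nakamura and K. Shibata, {\em A counterexample to the PIA conjecture for minimal log discrepancies}, Duke Math. J. (2026).

\bibitem[NS26b]{NS3} Y. Nakamura and K. Shibata, {\em A characterization of virtually free actions via arc spaces and its application to the lower semi-continuity conjecture}, arXiv:2606.24592.

\bibitem[NS26c]{NS4} Y. Nakamura and K. Shibata, {\em Precise inversion of adjunction in dimension four}, arXiv:2611.38971.

\bibitem[NU14]{NU} W. Niu and B. Ulrich, {\em A note on Mather-Jacobian multiplier ideals}, arXiv preprint, 2014.

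\bibitem[Pre26]{Pre} {\em Lower semi-continuity of minimal log discrepancies implies precise inversion of adjunction for dlt pairs}, preprint, arXiv:2612.20564.

\bibitem[Tem16]{Tem} M. Temkin, {\em Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016, 195--285.

\bibitem[Yas04]{Yas} T. Yasuda, {\em Twisted jets, motivic measures and orbifold cohomology}, Compos. Math. 140 (2004), 396--422.

\bibitem[ZS60]{ZS} O. Zariski and P. Samuel, {\em Commutative algebra}, Vol. II, Van Nostrand, 1960.

\bibitem[Zhu13]{Zhu} Z. Zhu, {\em Log canonical thresholds in positive characteristic}, arXiv:1308.5445.

\end{thebibliography}

\end{document}
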